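\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}
\title[Twisted hyperbolization]{Twisted hyperbolization: a stable Kan--Thurston theorem for even-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 57N15, 57R65; Secondary 57Q20, 20J06}
\keywords{plus construction, acyclic map, aspherical manifold, hyperbolization}

\begin{abstract}
By a theorem of Kan and Thurston, every connected complex can be obtained from an aspherical one by Quillen's plus construction. For closed manifolds of even dimension, the corresponding statement conflicts with the Hopf--Thurston conjecture on the sign of the Euler characteristic. We show that it holds after stabilization. If $M$ is any closed connected piecewise-linear manifold of dimension $2m\geq4$ then, for all large $k$, there is an acyclic map from a closed aspherical $2m$-manifold to $M\#k(S^m\times S^m)$. Thus $M$ has a hyperbolization that changes homology, with arbitrary local coefficients, only in the middle dimension. The proof uses a twisted form of hyperbolization in which unwanted homology is cancelled by monodromy around circles.
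\end{abstract}
\maketitle

\section{Introduction}

This paper is about running the manifold plus construction backwards. Given a closed manifold $B$ and a suitable perfect normal subgroup of $\pi_1(B)$, that construction (see \cite{GT}) produces a closed manifold with the same homology and a smaller fundamental group. We ask which manifolds arise from an \emph{aspherical} $B$.

For complexes there is no restriction, by the theorem of Kan and Thurston \cite{KT}. The question of whether every closed oriented manifold of dimension $\geq4$ is homology equivalent to a closed aspherical manifold is recorded in \cite[\S5]{LMR}. Gromov's hyperbolization \cite{Gr}, \cite{DJ} replaces a manifold by an aspherical one, but it adds homology, beginning in degree one. As Leary points out \cite[\S12]{Le}, the $2$-sphere shows that some addition cannot be avoided in general. Our main result is that in every even dimension, just as for surfaces, it is enough to add handles in the middle dimension.

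\begin{theorem}[Stable Manifold Kan--Thurston Theorem]\label{main}
Let $M$ be a closed connected piecewise-linear manifold of dimension $2m\geq4$. For every sufficiently large $k$ there exist a closed aspherical piecewise-linear $2m$-manifold $B$ and an acyclic map
\[
B\longrightarrow M\#k(S^m\times S^m).
\]
\end{theorem}

\begin{remark}
(a) An acyclic map induces isomorphisms on homology with all local coefficients from its target; equivalently, it is a plus construction. No assumption is made on $\pi_1(M)$, and $M$ need not be orientable.

\noindent(b) The Hopf--Thurston conjecture asserts that $(-1)^m\chi(B)\geq0$ for a closed aspherical $2m$-manifold $B$. Each summand $S^m\times S^m$ raises $(-1)^m\chi$ by $2$, so the conjecture would make stabilization necessary whenever $(-1)^m\chi(M)<0$. We do not determine the least possible $k$.
\end{remark}

The closest earlier results known to us are the following. Hausmann \cite{Ha} showed that for a finite complex the Kan--Thurston group can be taken to be a duality group. Myers \cite{My} showed that every closed oriented $3$-manifold is homology cobordant to a hyperbolic one. In dimension $4$ there are aspherical manifolds with the homology of $S^4$ \cite{RT} and of certain connected sums of copies of $S^2\times S^2$ \cite{Ba}.

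The proof has two parts. In Section \ref{twisted} we show that a manifold made of an aspherical piece and of pieces with compatible circle actions can be hyperbolized with no change in homology. The model case is the replacement of a solid torus by a fibered knot exterior, as in knot surgery \cite{FS}. Our hyperbolized cubes are a variant of Gromov's, and the asphericity argument follows Maunder's proof \cite{Ma} of the Kan--Thurston theorem. In Section \ref{stable} we show that every even-dimensional manifold is stably homology equivalent to a manifold of that kind. There we imitate the Lefschetz hyperplane theorem, and then use equivariant versions of surgery below the middle dimension and of handle subtraction \cite{Wa}. Section \ref{applications} contains some consequences.

\section{Preliminaries}

This section collects the background material and terminology that we need:
\begin{itemize}
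\item acyclic maps,
\item gluing aspherical spaces and manifolds,
\item Gromov's hyperbolization, and
\item toric decompositions.
\end{itemize}
Manifolds, polyhedra, bundles and group actions are piecewise-linear, and $\tau_Z$ denotes the tangent microbundle of $Z$. We write $T=\RR/\ZZ$.

We use general position and transversality freely, along with the following standard fact about the \emph{stable range}. If an embedded $d$-sphere or $d$-disk has codimension greater than $d$, then every stable framing of its normal bundle is homotopic to a framing, relative to any framing already given on the boundary.

\subsection{Acyclic maps}

A map $Y\to X$ of connected complexes is \emph{acyclic} if it induces isomorphisms on homology with coefficients in $\ZZ[\pi_1(X)]$. It then does so for every local system on $X$. Moreover $\pi_1(Y)\to\pi_1(X)$ is onto with perfect kernel, and $X$ is homotopy equivalent to the plus construction on $Y$ with respect to that kernel. See \cite{HH}.

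\subsection{Gluing aspherical spaces and manifolds}

A polyhedron will be called \emph{aspherical} if each of its components is. A subpolyhedron is \emph{incompressible} if its inclusion is injective on $\pi_1$ at every base point. The next lemma goes back to Whitehead; see \cite{SW}.

\begin{lemma}\label{glue}
Let $Y=Y_1\cup Y_2$. If $Y_1$, $Y_2$ and $Y_1\cap Y_2$ are aspherical, and $Y_1\cap Y_2$ is incompressible in both $Y_1$ and $Y_2$, then $Y$ is aspherical and each $Y_i$ is incompressible in $Y$.
\end{lemma}

\begin{lemma}\label{local}
Let $L$ be a finite cell complex. Let $X$ be a polyhedron that is a union of compact manifolds $X(c)$ with disjoint interiors, one for each cell $c$ of $L$. Suppose that $\dim X(c)=\dim c$ and $\partial X(c)=\bigcup_{c'<c}X(c')$. Then a neighborhood in $X$ of an interior point of $X(c)$ is homeomorphic to a neighborhood in $L$ of an interior point of $c$, by a homeomorphism matching each $X(c')$ with $c'$.
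\end{lemma}

\begin{proof}
The links of the two points in $X(c)$ and in $c$ are spheres of the same dimension. For $c'>c$, the links in $X(c')$ and in $c'$ are balls, each bounded by the union of the links in the intermediate faces. Choose a homeomorphism of the spheres, extend it over the balls in order of increasing dimension, and take its cone.
\end{proof}

\subsection{Gromov's hyperbolization}

A cubical complex is \emph{nonpositively curved} if its vertex links are flag complexes. Such a complex is aspherical \cite{Gr}. A cubical $n$-manifold is \emph{foldable} if it has a cubical map to $[-1,1]^n$ that is injective on each cube.

Gromov's second construction \cite[3.4]{Gr} assigns to a triangulated closed $n$-manifold $K$ a foldable, nonpositively curved cubical $n$-manifold $\mathcal G(K)$. It is defined simplex by simplex. The next hyperbolized simplex is a stably parallelizable $(n+1)$-manifold $\mathcal X$, with faces corresponding to those of $\Delta^{n+1}$ and with boundary $\mathcal G(\partial\Delta^{n+1})$. See \cite[\S4c]{DJ} and \cite[\S7]{CD}. We need the following well-known consequence.

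\begin{lemma}\label{gromov}
For every closed $n$-manifold $M$ there are a compact manifold $Z_0$ with $\partial Z_0=M\sqcup V$, a retraction $f:Z_0\to M$, and a stable isomorphism $b:\tau_{Z_0}\to f^*\tau_M$, where $V$ is a foldable, nonpositively curved cubical manifold.
\end{lemma}

\begin{proof}
Embed $\mathcal X$ in $\Delta^{n+1}\times\RR^s$, for $s$ large, with trivial normal bundle. Choose the embedding to preserve faces, to be transverse to them, and to be standard near the vertices. The cone on the barycentric subdivision $M'$ has a nondegenerate simplicial map to $\Delta^{n+1}$. Pull back along this map, and delete the part lying over a small open neighborhood of the cone point. The result is a submanifold $Z_0\subseteq M\times[0,1]\times\RR^s$ with trivial normal bundle and with boundary $M\sqcup\mathcal G(M')$. Let $f$ be the projection.
\end{proof}

\subsection{Toric decompositions}

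A \emph{toric decomposition} of a closed manifold $N$ is a cover by compact subpolyhedra $E,R_1,\dots,R_r$, together with an action of $T$ on each $R_j$, such that:
\begin{itemize}
\item each $R_j\cap R_i$ and each $R_j\cap E$ is invariant under the $j$th action, and
\item for each nonempty $I\subseteq\{1,\dots,r\}$, the actions indexed by $I$ commute on $R_I=\bigcap_{j\in I}R_j$, and make it a principal $T^I$-bundle over a polyhedron $W_I$.
\end{itemize}
Away from $E$, this resembles a polarized $T$-structure in the sense of Cheeger and Gromov \cite{CG}. The decomposition is \emph{aspherical} if $E$ is aspherical and, for every $I$ and every $T^I$-orbit $\mathcal O\subseteq E\cap R_I$, the restriction $H^1(E;\ZZ)\to H^1(\mathcal O;\ZZ)$ is onto. Nothing is assumed about the homotopy types of the $R_j$.

\section{Twisted hyperbolization}\label{twisted}

In this section we hyperbolize a manifold that has an aspherical toric decomposition without changing its homology. We first build hyperbolized cubes that carry automorphisms with no invariant reduced homology. Those automorphisms then serve as monodromy around the orbits.

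\subsection{Hyperbolized cubes with monodromy}

Choose primes $\ell_d,\ell_d'$ for $d\geq2$, all distinct, and put $n_d=\prod_{i=2}^d\ell_i\ell_i'$. Let $F_d$ be the fiber surface of the $(\ell_d,\ell_d')$ torus knot, and let $\psi_d$ be its monodromy, taken to be the identity on a collar of $\partial F_d$. On $H_1(F_d;\ZZ)$ the map $\psi_d$ has order dividing $\ell_d\ell_d'$, and $\psi_d-1$ is invertible. So, over any algebraically closed field, its eigenvalues are $\ell_d\ell_d'$th roots of unity other than $1$. Collapsing the complement of the collar gives a map $\kappa:F_d\to D^2$ with $\kappa\psi_d=\kappa$ that identifies the boundaries and takes interior to interior.

For a finite totally ordered set $S$, let $\square^S=[-1,1]^S$, with coordinates $t_v$. If $o$ is the first element of $S$, then $\square^S$ has \emph{halves} $\square^S_\pm=\{\pm t_o\geq0\}$ and a \emph{mirror} $\square^S_0=\{t_o=0\}$. Each face of $\square^S$ is a copy of some $\square^{S'}$. By a \emph{block} we mean a face, a half of a face, or the mirror of a face.

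\begin{lemma}\label{cubes}
For each $S$ there are a polyhedron $X^S$, a map $p:X^S\to\square^S$, and commuting homeomorphisms $\varphi_v$ $(v\in S)$ of $X^S$ with $p\varphi_v=p$, having the properties below. We write $X(L)=p^{-1}(L)$, $\Phi=\prod_v\varphi_v$ and $d=|S|$.
\begin{enumerate}
\item Over each facet $t_v=\pm1$, the space $X^S$ is identified with $X^{S-v}$, compatibly with $p$ and with the $\varphi_w$ for $w\neq v$, and $\varphi_v$ is the identity there. These identifications agree on common faces. If $v$ is the last element of $S$, then $\varphi_v$ is the identity everywhere.
\item For each block $c$, the space $X(c)$ is a compact connected aspherical manifold of dimension $\dim c$, with incompressible boundary $X(\partial c)$.
\item For each block $c$ and each algebraically closed field, the eigenvalues of $\Phi$ on $\widetilde H_*(X(c))$ are $n_d$th roots of unity other than $1$.
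\item If $d\geq1$, then $X^S$ is the double of $X(\square^S_+)$ along $X(\square^S_0)$, compatibly with $p$, the $\varphi_v$, and the identifications in (1).
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $L$ is a cell complex whose cells are blocks satisfying (2) and (3). Then:
\begin{enumerate}
\item[(a)] $X(L)$ is aspherical, and $X(L')$ is incompressible in it for each subcomplex $L'$;
\item[(b)] if $L$ is a manifold, then $X(L)$ is a manifold with boundary $X(\partial L)$;
\item[(c)] the eigenvalues of $\Phi$ on the relative homology of the map $X(L)\to L$ are $n_d$th roots of unity other than $1$.
\end{enumerate}
For (a), induct on the number of cells. If $c$ is a maximal cell not in $L'$, then $X(\partial c)$ is aspherical and incompressible in $X(L-c)$ by induction, so Lemma \ref{glue} applies. The same induction with the Mayer--Vietoris sequence proves (c), and (b) follows from Lemma \ref{local}.

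We now induct on $d$. For $d\leq1$ let $X^S=\square^S$, with all maps the identity. For $d\geq2$, condition (1) defines everything over $\partial\square^S$. Let $h$ be the ball $\partial\square^S\cap\{t_o\geq0\}$, and put $H=X(h)$ and $G=X(\partial h)$. By (a) and (b), $H$ is an aspherical manifold with aspherical incompressible boundary $G$. By (4), $X(\partial\square^S)$ is the double of $H$.

Write $\partial F_d$ as a union of two arcs, $[0,1]$ and $a$, and define
\[
X(\square^S_+)=(H\times[0,1])\cup_{G\times[0,1]}(G\times F_d).
\]
Its boundary is the union of $H\times\{1\}$, which we identify with $X(h)$, and
\[
X(\square^S_0)=(H\times\{0\})\cup(G\times a)\cong H.
\]
The same construction, applied to $(h,\partial h,D^2)$ in place of $(H,G,F_d)$, gives a ball. Identify that ball with $\square^S_+$ by a homeomorphism extending the identity of $h$, and define $p$ to be $(p\times\mathrm{id})\cup(p\times\kappa)$. Let $\varphi_o$ act on $G\times F_d$ by $\varphi_o\times\psi_d$. In all other cases let $\varphi_v$ act by $\varphi_v\times\mathrm{id}$. Finally, define $X^S$ by doubling. Then (1) and (4) hold.

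The manifold $X(\square_+^S)$ is aspherical by Lemma \ref{glue}. If $d=2$, it is a surface other than a disk, so its boundary is incompressible. If $d>2$, then $G$ is connected, and the inclusion of the boundary induces
\[
\pi_1(H)*_{\pi_1(G)}\pi_1(H)\longrightarrow\pi_1(H)*_{\pi_1(G)}\bigl(\pi_1(G)\times\pi_1(F_d)\bigr).
\]
On the first factor this is the inclusion. On the second it is the inclusion followed by conjugation by $[\partial F_d]\notin\pi_1(G)$. Reduced words go to reduced words, so the map is injective.

By (c), the eigenvalues of $\Phi$ on $H_*(G)$ and on $\widetilde H_*(H)$ are $n_{d-1}$th roots of unity, and those on $\widetilde H_*(H)$ differ from $1$. Also
\[
H_*(X(\square^S_+),H)\cong H_{*-1}(G)\otimes H_1(F_d).
\]
Since $n_{d-1}$ is prime to $\ell_d\ell_d'$, the eigenvalues here are $n_d$th roots of unity other than $1$. This proves (2) and (3) for the two halves and the mirror. They follow for the whole cube from (a), (b) and (c).
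\end{proof}

\subsection{Collapsing the orbits}

For a simplicial map $q:N\to K$ and a vertex $v$ of $K$, let $x_v:N\to[0,1]$ be $q$ followed by the barycentric coordinate of $v$. For a simplex $\sigma$ of $K$, put
\[
O_\sigma=\{x_v>0\text{ for all }v\in\sigma\}.
\]
Each point of $N$ is uniquely a convex combination $\sum x_vz_v$, within one simplex, of points $z_v\in q^{-1}(v)$. Varying the weights shows that $O_\sigma$ deformation retracts onto the preimage $Y_\sigma$ of any interior point of $\sigma$.

\begin{lemma}\label{collapse}
Let $N$ have an aspherical toric decomposition. There are a surjective simplicial map $q:N\to K$ and a vertex $e$ (absent if $E$ is empty) such that:
\begin{enumerate}
\item $O_e\simeq E$, and $O_\sigma$ has the homotopy type of a torus for every simplex $\sigma\neq e$;
\item $H^1(O_\tau;\ZZ)\to H^1(O_\sigma;\ZZ)$ is onto whenever $\tau<\sigma$;
\item there are maps $\theta_v:O_v\to T$ and, for each $\sigma\neq e$, an orbit $\gamma_\sigma\subseteq O_\sigma$ of one of the circle actions, such that $\theta_v$ has degree one on $\gamma_\sigma$ for every vertex $v\neq e$ of $\sigma$.
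\end{enumerate}
\end{lemma}

\begin{proof}
We begin with an observation. Let $(W,W_0)$ be a compact polyhedral pair and $g:W_0\to K_0$ a piecewise-linear map. Then $g$ extends to a map $W\to K_1\supseteq K_0$ for which the preimage of $K_0$ is $W_0$ and the preimage of each other point is contractible.

To see this, triangulate so that $g$ is simplicial and $W_0$ is full in $W$, and pass to derived subdivisions for which $g$ is still simplicial. Send the vertices outside $W_0$ to distinct new vertices, and extend simplicially. A simplex not in $W_0$ has the form $\alpha*\beta$. Here $\beta$ corresponds to a chain $s_0<\dots<s_i$ of simplices not in $W_0$, and $\alpha$ is empty or lies in the simplex $s_0\cap W_0$. So a new point preimage is either a point or a copy of a point preimage of the linear map $g|(s_0\cap W_0)$, and the latter is convex.

Now send $E$ to a point $e$, and define $q$ on the sets $R_I$ in order of decreasing $|I|$. When $R_I$ is reached, $q$ is defined and $T^I$-invariant on its intersections with $E$ and with the $R_j$, $j\notin I$. It therefore descends to a subpolyhedron of $W_I$, and we extend it by the observation. At the end, triangulate so that $q$ is simplicial and so that $e$ and the $q(R_j)$ are subcomplexes.

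For $\sigma\neq e$, the space $Y_\sigma$ is a principal $T^{I(\sigma)}$-bundle over a contractible polyhedron, where $I(\sigma)=\{j:\sigma\subseteq q(R_j)\}$ is nonempty. So the inclusion of an orbit into $O_\sigma$ is a homotopy equivalence. This proves (1).

If $\tau<\sigma$, a simplex of $N$ mapping onto $\sigma$ contains a path in $O_\tau\cap R_{I(\sigma)}$ from $Y_\sigma$ to $Y_\tau$. Its translates form a homotopy, in $O_\tau$, from a $T^{I(\sigma)}$-orbit in $Y_\sigma$ to one in $Y_\tau$. If $\tau\neq e$, the inclusion $O_\sigma\subseteq O_\tau$ is thus equivalent to the coordinate inclusion $T^{I(\sigma)}\subseteq T^{I(\tau)}$. If $\tau=e$, it is equivalent to the inclusion of an orbit in $E$. This proves (2).

For (3), let $\theta_e$ be constant. For $v\neq e$, let $\theta_v$ represent the sum of the coordinates of $T^{I(v)}$. Let $\gamma_\sigma$ be any coordinate circle of $T^{I(\sigma)}$.
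\end{proof}

\subsection{The construction}

\begin{theorem}[Twisted Hyperbolization]\label{hyp}
Let $N$ be a closed $n$-manifold with an aspherical toric decomposition. Then there are a closed aspherical $n$-manifold $\widehat N$ and a map $\widehat N\to N$ that induces isomorphisms on homology with coefficients in any local system $\mathcal A$ on $N$ having trivial monodromy around the orbits.
\end{theorem}

\begin{proof}
\noindent\textbf{Step I. [Defining $\widehat N$]}
Apply Lemma \ref{collapse}, and order the vertex set $\mathcal V$ of $K$ with $e$ last. Choose $0<\delta<\delta'<1/(\dim K+1)$. Let $\lambda:\RR\to[-1,1]$ equal $-1$ on $(-\infty,\delta]$, equal $1$ on $[\delta',\infty)$, and be affine in between. The functions $t_v=\lambda(x_v)$ define a map $t:N\to\square^{\mathcal V}$.

For $S\subseteq\mathcal V$, let $\ZZ^S$ act on $X^S$ through the $\varphi_v$, and form the map
\[
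\mathcal T^S=X^S\times_{\ZZ^S}\RR^S\longrightarrow\square^S\times T^S .
\]
The open sets $O_\sigma'=O_\sigma\cap\{x_w<\delta\text{ for all }w\notin\sigma\}$ cover $N$. Over $O'_\sigma$, define $\widehat N$ to be the pullback of $\mathcal T^\sigma$ along $(t_v,\theta_v)_{v\in\sigma}$. On $O'_\sigma\cap O'_{\sigma'}$ we have $t_w=-1$ for all $w\notin\sigma\cap\sigma'$. By Lemma \ref{cubes}(1), both pullbacks are canonically identified there with the pullback of $\mathcal T^{\sigma\cap\sigma'}$. So they fit together to give a compact polyhedron $\widehat N$ and a map $\widehat N\to N$.

In other words, $\widehat N$ is the fiber product of $t$ and $p:X^{\mathcal V}\to\square^{\mathcal V}$, twisted by the infinite cyclic covers of the sets $O_v$ that the $\theta_v$ determine. Locally it is the untwisted fiber product.\medskip

\noindent\textbf{Step II. [$\widehat N$ is a manifold]}
Let $z$ be an interior point of a simplex $\rho$ of $N$, and let $S=\{v:\delta\leq x_v(z)\leq\delta'\}$. There is a vertex $u$ with $x_u(z)>\delta'$. For each $v\in S$, choose an edge of $\rho$ lying over the edge from $u$ to $v$. Translation in the directions of these edges identifies a neighborhood of $z$ with a product $U\times Y$, where $U$ is open in $\RR^S$ and $(x_v)_{v\in S}$ is the projection. The remaining $t_w$ are constant near $z$.

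So $\widehat N$ is locally the product of $Y$ with the pullback of $X^S$ along $\lambda^S:\RR^S\to\square^S$. That pullback is obtained from $X^S$ by attaching to each face its product with an orthant. By Lemma \ref{local} it is locally homeomorphic to $\RR^S$. Hence $\widehat N$ is a closed $n$-manifold.\medskip

\noindent\textbf{Step III. [Cutting $\widehat N$ into flat bundles]}
Let $c$ be a face of $\square^{\mathcal V}$. Let $S$ be its set of free coordinates, $\tau$ the set of coordinates equal to $1$ on $c$, and $\sigma=S\cup\tau$. Define
\[
N_c=\{\delta\leq x_v\leq\delta'\ (v\in S),\quad x_u\geq\delta'\ (u\in\tau),\quad x_w\leq\delta\ (w\notin\sigma)\}.
\]
Then $t^{-1}(\operatorname{int}c)\subseteq N_c\subseteq t^{-1}(c)$. We may ignore the faces for which $N_c$ is empty. For the others, $\sigma$ is a simplex, $\tau\neq\varnothing$, and $t^{-1}(c)\subseteq O_\tau$.

On $N_c$ the total excess $\sum_{u\in\tau}(x_u-\delta')$ is positive, by the choice of $\delta'$. So we may vary the $x_v$ within $[\delta,\delta']$, or shrink the $x_w$ to zero, and compensate by multiplying all the $x_u-\delta'$ by a common factor. The first operation gives a homeomorphism $N_c\cong c\times N_c'$ over $c$. The second shows that $N_c\hookrightarrow O_\sigma$ is a homotopy equivalence.

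It follows that the preimage $\widehat N_c$ of $N_c$ is a flat bundle over $N'_c\simeq O_\sigma$ with fiber $X(c)$ and with monodromy given by $(\theta_v)_{v\in S}$. Let $\partial\widehat N_c$ denote the subbundle with fiber $X(\partial c)$. Both bundles are aspherical, and $\partial\widehat N_c$ is incompressible in $\widehat N_c$.

For a subcomplex $L$ of $\square^{\mathcal V}$, let $\widehat N(L)$ be the preimage of $t^{-1}(L)$. If $c$ is a maximal cell of $L$, then
\begin{equation}\label{union}
\widehat N(L)=\widehat N(L-c)\cup_{\partial\widehat N_c}\widehat N_c .
\end{equation}

\noindent\textbf{Step IV. [Asphericity]}
We claim that $\partial\widehat N_c$ is incompressible in $\widehat N(\partial c)$. We may assume that $S\neq\varnothing$, so that $O_\sigma$ is a homotopy torus. Consider a loop in $\partial\widehat N_c$ that contracts in $\widehat N(\partial c)$. Its image in $N$ contracts in $O_\tau$, and $\pi_1(O_\sigma)\to\pi_1(O_\tau)$ is injective by Lemma \ref{collapse}(2). So the loop can be moved into a fiber $X(\partial c)$.

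By Lemma \ref{collapse}(2) again, for each $v\in S$ the infinite cyclic cover of $O_{\tau\cup v}$ given by $\theta_v$ extends over $O_\tau$. Since $\varphi_v$ is the identity where $t_v=-1$, we may use the extended covers to describe $\widehat N(\partial c)$. This yields a map
\[
\widehat N(\partial c)\longrightarrow X(\partial c)\times_{\ZZ^S}\RR^S
\]
whose restriction to our fiber is homotopic to the inclusion of a fiber over $T^S$. That inclusion is injective on $\pi_1$, which proves the claim.

We now show, by induction on the number of cells of $L$, that $\widehat N(L)$ is aspherical and that $\widehat N(L')$ is incompressible in it for each subcomplex $L'$. Let $c$ be a maximal cell of $L$ not in $L'$. By the claim and the inductive hypothesis, $\partial\widehat N_c$ is incompressible in $\widehat N(L-c)$. So Lemma \ref{glue} applies to \eqref{union} and completes the induction.\medskip

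\noindent\textbf{Step V. [Homology]}
By \eqref{union} and the Mayer--Vietoris sequence, it suffices to show that
\[
\widehat N_c\to c\times N'_c\qquad\text{and}\qquad\partial\widehat N_c\to\partial c\times N'_c
\]
induce isomorphisms on homology with coefficients in $\mathcal A$. Again we may assume that $S\neq\varnothing$. Both are maps of bundles over the homotopy torus $N_c'$. Their relative homology is computed by a spectral sequence with $E^2_{i,j}=H_i(N'_c;\mathcal K_j)$. Here $\mathcal K_*$ is the relative homology of $X(L)\to L$, for $L=c$ or $\partial c$, with coefficients in a stalk of $\mathcal A$.

The loop $\gamma_\sigma$ acts trivially on $\mathcal A$. It acts on $X(c)$ by $\Phi^{\pm1}$, by Lemma \ref{collapse}(3) and because $\varphi_e$ is the identity. By (c) in the proof of Lemma \ref{cubes}, $\Phi-1$ is invertible on the relative homology of $X(L)\to L$ over every field. Since the homology is finitely generated, the same is true over $\ZZ$, and so with all coefficients.

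Thus $\gamma_\sigma-1$ is an automorphism of the local system $\mathcal K_j$. As $\gamma_\sigma$ is central in $\pi_1(N'_c)$, this automorphism induces zero on $H_i(N_c';\mathcal K_j)$. Hence $E^2=0$.
\end{proof}

\section{The Stable Manifold Kan--Thurston Theorem}\label{stable}

Fix a closed connected manifold $M$ of dimension $2m\geq4$. Put $\pi=\pi_1(M)$, $\Lambda=\ZZ[\pi]$ and $M_k=M\#k(S^m\times S^m)$. In this section we prove the following result, which supplies the input for Theorem \ref{hyp}.

\begin{theorem}[Stable Toric Decomposition]\label{toric}
For every sufficiently large $k$ there are a closed $2m$-manifold $N^*$ with an aspherical toric decomposition and an acyclic map $N^*\to M_k$ that takes each orbit to a null-homotopic loop.
\end{theorem}

We will find $N^*$ by modifying a cobordism. A \emph{toric cobordism} is a compact $(2m+1)$-manifold $Z$, with $\partial Z=M\sqcup N$, together with the following data.
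\begin{itemize}
\item An aspherical toric decomposition $N=E\cup R_1\cup\dots\cup R_m$ whose pieces are faces of $Z$; that is, they meet locally like the facets of an orthant. We require $E$ to have the homotopy type of an $m$-dimensional complex.
\item An extension of the $j$th circle action to a neighborhood of $R_j$ in $Z$, for each $j$. These extensions preserve faces and commute.
\item A retraction $f:Z\to M$ and a stable isomorphism $b:\tau_Z\to f^*\tau_M$, both invariant under the $j$th action near $R_j$, for each $j$.
\end{itemize}
We set $R_\varnothing=W_\varnothing=Z$. Then $W_I$ is a compact manifold of dimension $2(m-|I|)+1$ for every $I\subseteq[m]=\{1,\dots,m\}$. We also put $R=R_1\cup\dots\cup R_m$.

\begin{proof}[Proof of Theorem \ref{toric}]\ \newline
\noindent\textbf{Step I. [Finding a toric cobordism]}
Take $Z_0$, $V$, $f$ and $b$ from Lemma \ref{gromov}, and let $(y_1,\dots,y_{2m}):V\to[-1,1]^{2m}$ be a folding. The hypersurfaces $\{y_i=0\}$ have commuting bicollars, with parameters $y_i$. Extend the $y_i$ to maps $Z_0\to[-1,1]$ that equal $1$ on $M$. By transversality, applied to one function at a time, we may assume that the sets $\{|y_i|\leq\frac12\}$ are commuting bicollars in $Z_0$ as well.

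Pair the coordinates as $z_j=(y_{2j-1},y_{2j})$, and let $A$ be the annulus $[-1,1]^2-(-\frac14,\frac14)^2$. Define
\[
Z=\{z_j\in A\text{ for all }j\},\qquad E=Z\cap V,
\]
and let $R_j$ be the part of $Z$ where $z_j$ lies on the inner boundary of $A$. Identify $A$ with $T\times[0,1]$. Rotation of $z_j$, using the bicollars, gives the $j$th circle action near $R_j$. Note that $R_{[m]}$ is nonempty.

Radial retraction of $A$ onto its outer boundary induces a deformation retraction of $E$ onto a subcomplex $V'$ of $V$. It consists of the cubes in which, for each $j$, at most one of $y_{2j-1}$ and $y_{2j}$ varies. So $\dim V'\leq m$. A vertex link of $V'$ is obtained from the corresponding link of $V$ by deleting certain edges, along with all simplices containing them. It is therefore still a flag complex, and $E$ is aspherical. The map $(z_j):E\to A^m$ takes each orbit homeomorphically onto a coordinate torus. Hence the toric decomposition is aspherical.

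After a homotopy, $f$ and $b$ are constant along the bicollars. Then $f$ is invariant. The isomorphism $b$ fails to be invariant only because the constant framing $\epsilon$ of $A$ differs from its $T$-invariant framing $\iota$. Let $g=\iota\epsilon^{-1}$, an automorphism of the trivial plane bundle over $A$, and replace $b$ by
\[
b\oplus z_1^*g\oplus\dots\oplus z_m^*g .
\]
The stable framing $\epsilon\oplus g$ of $A$ is homotopic to $\iota\oplus\mathrm{id}$. Apply this homotopy near each $R_j$. For different $j$ the homotopies involve different coordinates and different summands, so together they make $b$ invariant.\medskip

\noindent\textbf{Step II. [Making the faces highly connected]}
The map $f$, together with a classifying map for $R_I\to W_I$, gives a map $W_I\to M\times BT^I$. We will make this map $(m-|I|)$-connected for every $I$, including $I=\varnothing$, without changing $E$. For $I=[m]$ there is nothing to do. We treat the other sets in order of decreasing size.

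Let $d<m-|I|$, and consider an element of $\pi_{d+1}(M\times BT^I,W_I)$. Represent it by an embedded $d$-sphere in the interior of $W_I$, with a null-homotopy of its image in $M$ and a trivialization of the torus bundle near it. Using these, the invariant isomorphism $b$ gives a stable framing of the normal bundle of the sphere. We are in the stable range, so it comes from an embedding $S^d\times D^a\to W_I$. This embedding extends to an equivariant one,
\[
T^I\times S^d\times\Omega\longrightarrow Z,\qquad\Omega=D^a\times[0,1]^I,
\]
in which $R_j$, for $j\in I$, corresponds to the face $s_j=0$ of $[0,1]^I$. The image misses all other faces.

Let $\partial_+\Omega$ be the closure of the part of $\partial\Omega$ lying in none of the faces $s_j=0$. Replace $T^I\times S^d\times\Omega$ by $T^I\times D^{d+1}\times\partial_+\Omega$. By the choice of framing, $f$ and $b$ extend over the handle $D^{d+1}\times\Omega$, and so they extend invariantly over the new piece. The result is again a toric cobordism.

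On $W_I$ this operation is an ordinary surgery on the given element, and $W_J$ is unchanged unless $J\subseteq I$. Since $\dim W_I=2(m-|I|)+1$, finitely many such surgeries give the desired connectivity, exactly as in \cite[Th.1.2]{Wa}.

The map $R_I\to M\simeq M\times ET^I$ is a pullback of $W_I\to M\times BT^I$ along a fibration, so it has the same connectivity. We have therefore arranged that
\begin{equation}\label{conn}
\begin{gathered}
f:Z\to M\text{ is $m$-connected, and}\\
(Z,R_I)\text{ is $(m-|I|)$-connected for all }I\neq\varnothing .
\end{gathered}
\end{equation}
In particular $\pi_1(Z)=\pi$. From now on, homology has coefficients in $\Lambda$.\medskip

\noindent\textbf{Step III. [Representing the remaining homology by cubes]}
Let $C=[-1,1]^m$, and let $C_j$ be the union of the two facets on which the $j$th coordinate is $\pm1$. A \emph{cube} in $Z$ is a map $u:C\to Z$ with $u(C_j)\subseteq R_j$ for all $j$. We claim that $H_i(Z,R)=0$ for $i<m$, and that $H_m(Z,R)$ is generated by the classes of finitely many cubes.

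Work in the universal cover $\widetilde Z$, and let $\widetilde R_I$ be the preimage of $R_I$. The groups $H_*(Z,R)$ are computed by the Mayer--Vietoris double complex of singular chains, whose term in total degree $i$ is
\[
\bigoplus_{I\neq\varnothing}S_{i-|I|+1}(\widetilde Z,\widetilde R_I).
\]
By \eqref{conn} there is no homology in degrees $i<m$. So $H_m(Z,R)$ is the lowest homology of a finite free $\Lambda$-complex, and it is finitely generated.

Say that a face of $C$ has \emph{type} $I$ if $I$ is the set of coordinates that are constant on it. For a proper face $F$, let $F^*$ be the cone on $F$ from the center of $C$. A cube $u$ in $\widetilde Z$ is represented in the double complex by the cycle $(u_I)$, where $u_I$ is a signed sum of the chains $u|F^*$ over the faces $F$ of type $I$.

Let $(c_I)$ be any $m$-cycle, and let $I$ be maximal with $c_I\neq0$. Put $d=m-|I|$. Then $c_I$ is a $(d+1)$-cycle of the $d$-connected pair $(\widetilde Z,\widetilde R_I)$. So it is homologous to a sum of disks $\alpha:(D^{d+1},S^d)\to(\widetilde Z,\widetilde R_I)$. We may take each $\alpha$ to be based at a point $x\in\widetilde R_{[m]}$. This is automatic if $d=0$, and otherwise $\widetilde R_I$ is connected.

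Given $\alpha$, we build a cube $u$. Fix a face $F_0$ of type $I$. Let $u$ be the constant $x$ at the center and on $F^*$ for every face $F$ not containing $F_0$, and let $u|F_0^*$ represent $\alpha$. Treat the remaining proper faces $F$ in order of increasing dimension. Such a face has type $J\subsetneq I$. The map $u$ is already defined on the cone over $\partial F$, which is a disk of dimension $m-|J|$ whose boundary maps into $\widetilde R_J$. By \eqref{conn} this disk can be homotoped into $\widetilde R_J$ rel boundary. The homotopy extends $u$ over $F^*$, with $u(F)\subseteq\widetilde R_J$.

For this cube, $u_I$ represents $\pm\alpha$, and $u_J=0$ unless $J\subseteq I$. So by subtracting cubes and a boundary we can remove $c_I$, while changing only those $c_J$ with $J\subsetneq I$. The claim follows by induction.\medskip

\noindent\textbf{Step IV. [Thickening cubes to products of pairs of pants]}
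Let $P$ be a pair of pants with boundary circles $a^-$, $a^+$ and $a^0$, each identified with $T$. Let $P_j^{\mathrm{in}}$ and $P_j^{\mathrm{out}}$ be the subsets of $P^m$ where the $j$th coordinate lies on $a^-\cup a^+$ and on $a^0$, respectively. On both, $T$ acts by rotating that coordinate.

Join $a^-$ to $a^+$ by an arc, identified with $[-1,1]$, so that $C\subseteq P^m$. The surface $P$ is a collar on $a^-\cup a^+$ with one $1$-handle attached. Hence $P^d$ is a collar on the union of its inner faces with one $d$-handle attached, and the core of that handle is $[-1,1]^d$.

We claim that, given finitely many cubes, there are pairwise disjoint embeddings
\[
P^m\times[0,1]\longrightarrow Z-(M\cup E),
\]
one for each cube, with the following properties. The preimage of $R_j$ is $P^{\mathrm{in}}_j\times[0,1]$, and the embedding is equivariant there. Its restriction to $C$ is homotopic through cubes to the given cube.

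Let $u$ be one of the cubes, pushed off $M\cup E$, and let $\Gamma=a^-\cup[-1,1]\cup a^+$. Every point of $\Gamma^m$ has the form $g\cdot y$, with $g\in T^I$ and $y\in\bigcap_{j\in I}C_j$, for some $I$. So the formula $u(g\cdot y)=g\cdot u(y)$ extends $u$ over $\Gamma^m$. Compose with a retraction $P\to\Gamma$ in each factor, chosen to be equivariant near $a^\pm$. This gives a map $\bar u:P^m\times[0,1]\to Z$ that is equivariant near each inner face.

Since $f$ is invariant, $f\bar u$ factors through the contractible space $C$. So $b$ gives a stable trivialization of $\bar u^*\tau_Z$ that is invariant near the inner faces. Choose a stable framing of $P$ that is invariant near $a^\pm$. Together these give an invariant stable isomorphism $\beta:\tau_{P^m\times[0,1]}\to\bar u^*\tau_Z$.

We deform $(\bar u,\beta)$ equivariantly to an embedding and its differential, working near the faces $\bigcap_{j\in I}P_j^{\mathrm{in}}\times[0,1]$ in order of decreasing $|I|$. The last stage, $I=\varnothing$, is the whole space. All of the cubes are treated at once.

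Put $d=m-|I|$. Modulo $T^I$, each component of such a face is a copy of $P^d\times[0,1]$, mapping to the $(2d+1)$-manifold $W_I$. A collar of its inner faces has already been embedded, as a collar on part of $\partial W_I$, so only one $d$-handle remains. By general position the cores of these handles can be embedded, disjointly from each other and from the collars. The isomorphism $\beta$ gives a stable normal framing of each core, extending the framing on its boundary. The codimension is $d+1$, so we are in the stable range, and the handle can be embedded compatibly with $\beta$. Lift the deformation to $R_I$, and extend it equivariantly over a neighborhood using collars. This proves the claim.\medskip

\noindent\textbf{Step V. [Removing the thickened cubes]}
Apply Step IV to a finite list of cubes that generates $H_m(Z,R)$, and let $Q$ be the union of the images. Let $Z^*$ be the closure of $Z-Q$, and write $\partial Z^*=M\sqcup N^*$. The closed manifold $N^*$ is covered by the sets
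\[
E^*=E\sqcup\bigsqcup\bigl(P^m\times\{0,1\}\bigr),\qquad
R_j^*=\overline{R_j-Q}\ \sqcup\ \bigsqcup\bigl(P_j^{\mathrm{out}}\times[0,1]\bigr),
\]
where the unions run over the cubes. Each $R^*_j$ carries a circle action. On the frontier of $Q$, every one of these actions is rotation of the corresponding coordinate of $P^m$. So we have a toric decomposition of $N^*$. It is aspherical, because $P^m$ is aspherical and $H^1(P;\ZZ)$ maps onto the first cohomology of each boundary circle.

All orbits become null-homotopic under $f$. For the old orbits this holds because $f$ is invariant. For the new ones it holds because $f$ is null-homotopic on each component of $Q$.

Up to homotopy, $R\cup Q$ is $R$ with an $m$-cell attached along each cube. So $H_i(Z,R\cup Q)=0$ for $i\leq m$, by Step III. Since $E$ has the homotopy type of an $m$-complex, Poincar\'e duality gives
\[
H_i(N\cup Q,R\cup Q)\cong H_i(E,\partial E)=0\qquad\text{for }i<m .
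\]
Excision and the sequence of a triple now give
\begin{equation}\label{van}
H_i(Z^*,N^*)\cong H_i(Z,N\cup Q)=0\qquad\text{for }i\leq m .
\end{equation}

\noindent\textbf{Step VI. [Identifying $N^*$]}
Turning the handles of $Q$ upside down, we see that $Z$ is obtained from $Z^*$ by attaching $(m+1)$-handles. So the retraction $f:Z^*\to M$ is $m$-connected. Thus $\pi_1(Z^*)=\pi$ and $H_i(Z^*,M)=0$ for $i<m$. By \eqref{van} and duality, the cohomology of $(Z^*,M)$ vanishes above degree $m$ with all coefficients. It follows that the only nonzero homology of this pair is $\mathcal H=H_m(Z^*,M)$, and that $\mathcal H$ is finitely generated and stably free (compare \cite[Lemma 2.3]{Wa}).

The dual of $\mathcal H$ is $H_{m+1}(Z,N\cup Q)$. Suppose that we add a constant cube to our list, replacing $Q$ by $Q'$. By \eqref{van} there is an exact sequence
\[
0\to H_{m+1}(Z,N\cup Q)\to H_{m+1}(Z,N\cup Q')\to\Lambda\to0 ,
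\]
so $\mathcal H$ is replaced by $\mathcal H\oplus\Lambda$. Hence, for every sufficiently large $k$, we can arrange that $\mathcal H$ is free of rank $k$.

By the Hurewicz theorem, $\mathcal H$ is the kernel of $\pi_m(Z^*)\to\pi_m(M)$. Represent a basis by disjoint embedded $m$-spheres in the interior of $Z^*$. Their normal bundles are stably trivial because of $b$, and hence trivial. Joining their neighborhoods to a collar on $M$ gives a submanifold
\[
Z_1=(M\times[0,1])\,\natural\,k(S^m\times D^{m+1})
\]
whose inclusion into $Z^*$ is a homotopy equivalence.

The closure $Z_2$ of $Z^*-Z_1$ is a cobordism from $M_k$ to $N^*$. Since $\pi_1(M_k)\to\pi_1(Z_1)$ is an isomorphism, van Kampen's theorem gives $\pi_1(Z_2)=\pi$. By excision $H_*(Z_2,M_k)=0$, so $M_k\hookrightarrow Z_2$ is a homotopy equivalence. By duality $H_*(Z_2,N^*)=0$. Therefore $N^*\hookrightarrow Z_2\simeq M_k$ is acyclic, and by Step V it takes the orbits to null-homotopic loops.
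\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $N^*\to M_k$ from Theorem \ref{toric}, and let $B\to N^*$ be given by Theorem \ref{hyp}. The local system $\Lambda$ has trivial monodromy around the orbits. So the composition $B\to M_k$ induces isomorphisms on homology with coefficients in $\Lambda$. In particular $B$ is connected, and the map is acyclic.
\end{proof}

\begin{remark}
The surgeries of Step II do not change the Euler characteristic of $N$, and neither does twisted hyperbolization. Each cube removed in Step V changes it by $2\chi(P^m)=2(-1)^m$, which is the effect of one summand $S^m\times S^m$.
\end{remark}

\section{Some consequences}\label{applications}

We first restate the result in the language of \cite{GT}. A compact cobordism $(W,A,B)$ is a \emph{plus cobordism} if $A\hookrightarrow W$ is a simple homotopy equivalence.

\begin{corollary}
Let $M$ be a closed connected manifold of dimension $2m\geq6$. For all large $k$ there is a plus cobordism $(W,A,B)$ in which $B$ is aspherical and $A$ is homotopy equivalent to $M\#k(S^m\times S^m)$.
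\end{corollary}

\begin{proof}
Take $B$ from Theorem \ref{main}. The map $\pi_1(B)\to\pi_1(M)$ is onto a finitely presented group and has perfect kernel. The Manifold Plus Construction \cite[Th.4.1]{GT} gives a plus cobordism $(W,A,B)$ for which $\pi_1(B)\to\pi_1(W)$ has that same kernel. Both $W$ and $M_k$ are then plus constructions on $B$ with respect to the same subgroup.
\end{proof}

Next, below the middle dimension, the Kan--Thurston theorem for finite complexes holds with closed manifolds as the aspherical spaces.

\begin{corollary}
Let $K$ be a finite connected complex and let $m\geq2$. There are a closed orientable aspherical $2m$-manifold $B$ and a map $B\to K$ that induces, for every local system on $K$, isomorphisms on homology in degrees less than $m$ and a surjection in degree $m$.
\end{corollary}

\begin{proof}
Let $M$ be the boundary of a regular neighborhood of the $m$-skeleton of $K$ in $\RR^{2m+1}$. The maps $M_k\to M\to K$ are $m$-connected, so the result follows from Theorem \ref{main}.
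\end{proof}

The range of isomorphisms cannot be improved. Indeed, Poincar\'e duality forces $H_{m-1}(B;\ZZ)$ and $H_m(B;\ZZ)$ to have isomorphic torsion subgroups.

\begin{corollary}
For each $m\geq2$ and all large $k$, there is a closed aspherical manifold with the integral cohomology ring of $\#k(S^m\times S^m)$. Moreover, consider a unimodular symmetric form over $\ZZ$ that is odd, or is even with signature divisible by $16$. After adding sufficiently many hyperbolic planes, it is the intersection form of a closed smooth aspherical $4$-manifold with perfect fundamental group.
\end{corollary}

\begin{proof}
For the first statement, take $M=S^{2m}$. For the second, use the classification of indefinite forms. After adding hyperbolic planes, the form is that of a connected sum of copies of $\pm\mathbb{C}P^2$, or of copies of $\pm K3$ and $S^2\times S^2$. Apply Theorem \ref{main} to this connected sum, and recall that piecewise-linear $4$-manifolds are smoothable.
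\end{proof}

\end{document}
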